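\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainA}{Theorem \ref{thm:main}}
\newtheorem*{mainB}{Theorem \ref{thm:growth}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\bZ{\mathbb{Z}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\BSpin}{BSpin}
\DeclareMathOperator{\SO}{SO}

\begin{document}
\title{Disc fillings and Chern--Simons integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $k\ge 4$ we determine, up to polynomial equivalence, the least volume
of a disc of bounded geometry whose boundary is a given Riemannian
$k$-sphere. Chern--Simons integrals are the only obstructions to a filling
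of polynomial volume. It follows that the disc filling function grows
polynomially if $k\not\equiv 3$ mod $4$ and exponentially if $k\equiv 3$
mod $4$. For $k\ge4$ this settles the Riemannian form of a problem of
Manin and Weinberger.
\end{abstract}
\maketitle

\section*{Introduction}

Every sphere bounds a disc. We ask how large the disc has to be when the
sphere carries a complicated metric and the local geometry of the disc is
kept under control. We begin by recalling what is known when the topology
of the filling is left free, and then describe the two objects in the
title.

\subsection*{Filling manifolds}
A Riemannian manifold has \emph{bounded geometry} if its sectional
curvatures lie in $[-1,1]$ and its injectivity radius is at least one. Its
volume is then a measure of its complexity. Gromov \cite{Gr1} conjectured
that a null-cobordant manifold of bounded geometry and volume $V$ bounds a
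manifold of bounded geometry and volume $O(V)$. Chambers, Dotterrer, Manin
and Weinberger \cite{CDMW} proved the bound $O(V^{1+\ep})$, and Manin and
Weinberger \cite{MW} did the same for triangulations of bounded vertex
degree. These fillings come from transversality, and nothing is known about
their topology.

\subsection*{Disc fillings}
Let $F_k(V)$ be the volume needed to fill every $k$-sphere of bounded
geometry and volume at most $V$ by a \emph{disc} of bounded geometry.
Gromov \cite{Gr1} explained why $F_2$ is linear. Manin and Weinberger
\cite[Section~2.1]{MW} introduced these functions for triangulated spheres,
because they govern the cost of removing vertices of high degree from a
triangulated manifold. They posed the problem of estimating them, pointing
out that no upper bound was known for any $k\ge3$, and they showed that
$F_{8j-1}$ is at least quadratic.

The obvious way to build a disc is to deform the metric to the round one.
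For $k\ge5$ this cannot give even a computable bound, by work of Nabutovsky
\cite{Na}. The alternative is to take an arbitrary filling and do surgery on
it, as in \cite{KM}. Here one meets integers which are exponentially large in
$V$. They occur as the twisting of a framing, and as the coefficients of the
homology classes to be killed. We will show that in most dimensions such an
integer need only cost a power of its number of digits.

\subsection*{Chern--Simons integrals}
Suppose that $k=4j-1$, and extend a metric $g$ on $S^k$ over a disc $D$, as a
product near the boundary. For each Pontryagin monomial $p_I$ of degree $4j$
put
\[
  P_I(g):=\int_D p_I .
\]
The Pontryagin numbers of a homotopy sphere vanish, so this real number
depends only on $g$. It lifts the Chern--Simons invariant \cite{CS} from
$\bR/\bZ$ to $\bR$. Write $P(g)$ for the largest of the $|P_I(g)|$, and put
$P(g):=0$ if $k\not\equiv3$ mod $4$. A disc of bounded geometry which fills
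$g$ has volume at least a constant times $P(g)$. This is the smooth form of
the obstruction used in \cite{MW}.

\subsection*{Outline of this paper}
Write $\Fill(g)$ for the least volume of a disc filling of $g$; the precise
definition is in Section~\ref{sec:defs}. Our main theorem says that there is
no further obstruction.

\begin{mainA}
For each $k\ge4$ there is a constant $C$ such that every metric $g$ of
bounded geometry and volume $V$ on $S^k$ satisfies
\[
  C^{-1}\bigl(V+P(g)\bigr)\le \Fill(g)\le C\bigl(V+P(g)\bigr)^C .
\]
\end{mainA}

Finding out how large $P(g)$ can be then gives the growth type of $F_k$.

\begin{mainB}
Let $k\ge4$. If $k\not\equiv3$ mod $4$ then $F_k$ is bounded by a polynomial.
If $k\equiv3$ mod $4$ then there are constants $c,C>0$ with
$e^{cV}\le F_k(V)\le e^{CV}$ for all large $V$.
\end{mainB}

The proof starts with two facts about Eilenberg--MacLane spaces.
Section~\ref{sec:hulls} shows that cocycles with exponentially large values
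are carried by models of polynomial size. Section~\ref{sec:coeff} shows that
exponentially large coefficients in a chain can be absorbed into those
values. Both are related to the polynomial-time homology of \cite{KMS,CKMVW},
which also relies on binary expansions. There, however, a coefficient costs
only its number of digits, whereas for us it is a number of sheets and costs
its full size.

In Section~\ref{sec:gauss} we use these facts to factor the Gauss map of the
sphere through a highly connected complex of polynomial size, in which the
sphere bounds a chain of polynomial mass. Section~\ref{sec:below} turns this
chain into a highly connected manifold and Section~\ref{sec:middle} turns the
manifold into a disc. Section~\ref{sec:growth} contains the examples of
exponential growth. The quantitative forms of some standard constructions are
collected in an appendix.

We work with Riemannian metrics throughout and do not translate the results
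to triangulations. The method gives nothing for $k=3$, and we do not estimate
the degree of the polynomial.

\section{Basic definitions}\label{sec:defs}

\subsection{The filling function}
Fix $k\ge4$, and put $n=k+1$ and $d=k+4$.

\begin{defn}
A \emph{disc filling} of a metric $g$ on $S^k$ is a Riemannian $n$-disc whose
boundary is isometric to $(S^k,g)$, which has a product collar of width one,
and whose double has sectional curvatures in $[-2,2]$ and injectivity radius
at least $1/2$. The infimum of the volumes of the disc fillings is
$\Fill(g)$. The supremum of $\Fill(g)$ over all $g$ of bounded geometry and
volume at most $V$ is $F_k(V)$.
\end{defn}

As in \cite{MW}, the filling is allowed slightly weaker local bounds than the
sphere. We use this room to run the Ricci flow for a short fixed time, slowly,
across a collar of fixed length. By Shi's estimates \cite{Sh} the collar has
the required geometry, and the metric at its far end has every covariant
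derivative of the curvature bounded. This changes $P_I(g)$ by $O(V)$. From now
on we assume that it has been done.

\subsection{Small and moderate objects}
If the upper bound in Theorem~\ref{thm:main} were false, there would be metrics
$g_\nu$ with $\Fill(g_\nu)\ge T_\nu^{\,\nu}$, where $T_\nu=2+V_\nu+P(g_\nu)$.
So it is enough to prove that $\Fill(g_\nu)\le T_\nu^{O(1)}$ for every sequence
of metrics. We fix a sequence, let every object depend on $\nu$, and drop $\nu$
from the notation. We write $L$ for the sphere with its metric and $D$ for the
smooth disc which it bounds.

\begin{defn}
A number is \emph{bounded} if it is $O(1)$ and \emph{small} if it is at most
$T^{O(1)}$ in absolute value. An integer is \emph{moderate} if it has a small
number of digits. An integer vector, matrix, polynomial or chain is small
(moderate) if its size, degree or number of terms is small and its
coefficients are small (moderate).
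\end{defn}

Thus every moderate vector is a sum $\sum_{a=0}^b2^a\xi_a$ in which $b$ and
the $\xi_a$ are small.

A \emph{small complex} is a simplicial set of bounded dimension with a small
number of non-degenerate simplices. Chains and cochains are normalised. A
\emph{small manifold} is a compact Riemannian manifold for which the volume,
the reciprocals of the injectivity radius and the collar width, and each
covariant derivative of the curvature are small. A map or homotopy is small
if each of its derivatives is small; for complexes we ask only for a small
Lipschitz constant. Small bundles, bundle isomorphisms and framings are defined
in the same way. A small embedding must in addition have a tubular
neighbourhood whose parametrisation is small and has a small inverse.

Lemma~\ref{lem:standard} says that general position and the attachment of
handles preserve smallness. We will use it without further comment. For
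integers we need the following theorem of Kannan and Bachem \cite{KB}.

\begin{lem}\label{lem:smith}
A moderate matrix can be brought to Smith normal form by moderate unimodular
matrices.
\end{lem}

In particular, a soluble moderate system of linear equations over $\bZ$ has a
moderate solution. The homology and cohomology of a small complex have bases
modulo torsion with moderate representatives, and every torsion class has a
moderate representative.

\section{Hulls}\label{sec:hulls}

In this section we show that a small subcomplex of an Eilenberg--MacLane space
can be enlarged to a small model of that space.

A $p$-simplex of $K(A,m)$ is an $A$-valued $m$-cocycle on $\Delta^p$. We always
take $m\ge2$. If $\kappa$ is an $A$-valued $(m+1)$-cocycle on a simplicial set
$B$, let $B_\kappa$ be the simplicial set of pairs $(\sigma,q)$, where $\sigma$
is a $p$-simplex of $B$ and $q$ is an $m$-cochain on $\Delta^p$ with
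$\delta q=\sigma^*\kappa$. This is a principal $K(A,m)$-bundle over $B$, and it
is the homotopy fibre of $\kappa$. We call the values of $q$ the \emph{labels}
of the simplex. The cochain
\[
  q_\sigma(i_0,\dots,i_m):=\sigma^*\kappa(0,i_0,\dots,i_m)
\]
trivialises the bundle over $\sigma$.

We will use two conditions on labels: that they are moderate or, when
$A=\bZ^b$, that all their coordinates are bounded. The word \emph{tame} stands
for either one. If $\kappa$ has tame values then the above trivialisations
preserve tameness.

\begin{defn}
Let $J$ be a small subcomplex, with tame labels, of $X=B_\kappa$ or
$X=K(A,m)$. A \emph{hull} of $J$ is a factorisation $J\ra J'\ra X$ of the
inclusion in which $J'$ is small and $J'\ra X$ is $d$-connected with tame
labels. We say that $X$ \emph{has hulls} if every such $J$ has one.
\end{defn}

\begin{lem}\label{lem:glue}
If $K(A,m)$ has hulls, $B$ is small and $\kappa$ has tame values, then
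$B_\kappa$ has hulls.
\end{lem}
\begin{proof}
Put $G=K(A,m)$ and let $X_p$ be the part of $B_\kappa$ over the $p$-skeleton.
We show by induction that $X_p$ has hulls. There are a bounded number of
steps.

The space $X_p$ is obtained from $X_{p-1}$ by attaching a copy of
$\Delta^p\times G$ along $\partial\Delta^p\times G$ for each non-degenerate
$p$-simplex $\sigma$. Given $J\subset X_p$, let
$J_\sigma\subset\Delta^p\times G$ be generated by the simplices of $J$ which lie
over $\sigma$ and are not in $X_{p-1}$. Choose a hull $F_\sigma\ra G$ of the
projection of $J_\sigma$ to $G$. Next choose a hull $H\ra X_{p-1}$ of the union
of $J\cap X_{p-1}$ and the images of all the $\partial\Delta^p\times F_\sigma$.
Attach the $\Delta^p\times F_\sigma$ to $H$ to form $J'$. This is small and the
inclusion of $J$ factors through it. The map $J'\ra X_p$ is a map of homotopy
pushouts which is $d$-connected on each of the three corners, so it is
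$d$-connected.
\end{proof}

\begin{lem}\label{lem:power}
If $b$ is small then $K(\bZ^b,m)$ has hulls for bounded labels.
\end{lem}
\begin{proof}
The $b$ projections of $J$ lie in a fixed finite subcomplex of $K(\bZ,m)$. By
attaching finitely many cells, we factor its inclusion through a $d$-connected
map $G_0\ra K(\bZ,m)$, where $G_0$ is a fixed finite simplicial set with one
vertex. This gives $\phi=(\phi_1,\dots,\phi_b)\colon J\ra G_0^b$. Let
$e=\max(d,\dim J)$ and let $E\subset G_0^b$ be the union of the subproducts
with at most $e$ factors. It has $O(b^e)$ non-degenerate simplices and its
inclusion is $d$-connected.

We deform $\phi$ into $E$ by the Alexander--Whitney method. Let $\sd J$ be the
$b$-fold edgewise subdivision \cite{BHM}, a small complex. Its $p$-simplices are
the simplices of $J$ with $b(p+1)$ vertices, grouped into $b$ consecutive
blocks. Restriction to the $j$th block is a weak equivalence
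$\pi_j\colon\sd J\ra J$. Taking an initial set of vertices from the first block
and the rest from the $j$th defines a simplicial homotopy from $\pi_1$ to
$\pi_j$. So $\phi\pi_1$ is simplicially homotopic to
$\phi':=(\phi_1\pi_1,\dots,\phi_b\pi_b)$.

Every simplex of $J$ is a degeneracy of one of dimension at most $e$, and so is
constant on all but $e$ of the blocks. Hence $\phi'$ lands in $E$. Let $J'$ be
the double mapping cylinder of $\pi_1$ and $\phi'$. It contains $J$, it is
equivalent to $E$, and the homotopy maps it to $G_0^b$. It is therefore a hull.
\end{proof}

\begin{prop}\label{prop:hull}
Suppose that $A$ is $\bZ$ or $\bZ/2$, that $B$ is small and that $\kappa$ is
moderate. Then $B_\kappa$ has hulls for moderate labels.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:glue} it suffices to treat $K(A,m)$. For $\bZ/2$ take a
skeleton. For $\bZ$, let $q$ be the tautological cocycle on $J$, and choose $b$
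small with $|q|<2^{b+1}$.

Let $X$ be the simplicial set of tuples $(q_0,\dots,q_b)$ of integral
$m$-cochains with $\delta q_0=0$. The simplicial set of all $m$-cochains is
contractible, so $q_0\colon X\ra K(\bZ,m)$ is a weak equivalence. Put
$q_{b+1}=0$ and use the coordinates
\[
  c_j:=\delta q_j,\qquad r_j:=q_j-2q_{j+1}.
\]
The only relations among them are $\delta c_j=0$ and
$\delta r_j=c_j-2c_{j+1}$, where $c_0=c_{b+1}=0$. So $X$ is the principal
$K(\bZ^{b+1},m)$-bundle over $K(\bZ^b,m+1)$ defined by the cocycle
$\lambda=(c_j-2c_{j+1})_j$.

Lift $J$ to $X$ by taking $q_j$ to be $q/2^j$ rounded towards zero. Then all
the $c_j$ and $r_j$ are bounded. By Lemma~\ref{lem:power} the image of $J$ in
the base has a hull $B'$. By Lemmas~\ref{lem:glue} and~\ref{lem:power} its
image in $B'_\lambda$ has a hull $J'$ with bounded labels. The composite
$J'\ra B'_\lambda\ra X\ra K(\bZ,m)$ is $d$-connected, and its labels
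$q_0=\sum2^jr_j$ are moderate.
\end{proof}

\section{Reducing the coefficients of a chain}\label{sec:coeff}

Hulls and linear algebra give fillings with moderate coefficients. To make the
coefficients small we trade them against the operation $s$ which doubles all
labels. Put
\[
  f_0(z):=\prod_{r=1}^d(z-2^r),\qquad f:=f_0^{\,d+1}.
\]
The first lemma expresses the fact, due to Eilenberg and MacLane \cite{EM},
that the homology of $K(A,m)$ is a polynomial functor of $A$.

\begin{lem}\label{lem:poly}
The operator $f_0(s)$ is zero on $\widetilde H_j(K(A,m))$ for $j\le d$.
\end{lem}
\begin{proof}
Put $G=K(A,m)$, and let $\lambda_*$ be the map on $\widetilde H_j(G)$ induced by
multiplication by an integer $\lambda$. For $S\subset\{1,\dots,j+1\}$ let
$\rho_S$ be the self-map of $G\times G^{j+1}$ which keeps the first factor and
the factors in $S$ and sends the others to zero. On $H_j$, the sum
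$\sum(-1)^{|S|}\rho_{S*}$ is, up to sign, the projection onto the summand
$\widetilde H_j(G_+\wedge G^{\wedge(j+1)})$, which is zero. Compose it with
$x\mapsto(\lambda x,x,\dots,x)$ on one side and with addition on the other.
This shows that the $(j+1)$st difference of $\lambda\mapsto\lambda_*$ vanishes.

As $0_*=0$, we get $\lambda_*=\sum_{i=1}^j\binom{\lambda}{i}a_i$ for some
endomorphisms $a_i$. Writing $f_0=\sum u_lz^l$, the coefficient of $a_i$ in
$f_0(s)$ is $\sum_lu_l\binom{2^l}{i}$. This is a rational combination of
$f_0(2),\dots,f_0(2^i)$, so it is zero.
\end{proof}

\begin{lem}\label{lem:digits}
Every moderate polynomial is of the form $R+fQ$ with $R$ small and $Q$
moderate. If $fQ$ is small then so is $Q$.
\end{lem}
\begin{proof}
By induction on the number of factors it is enough to replace $f$ by $z-a$ with
$a\ge2$. For the first statement, take $R$ from the base $a$ expansion of the
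value at $a$. The second follows from $\|(z-a)Q\|_1\ge(a-1)\|Q\|_1$.
\end{proof}

In the next statement all chains have moderate labels.

\begin{prop}\label{prop:compress}
Let $B_\kappa$ be as in Proposition~\ref{prop:hull}. Let $c$ be a moderate
$n$-chain in $B_\kappa$ whose boundary and whose projection to $B$ are both
small. Then $c$ differs from a small chain by a boundary.
\end{prop}
\begin{proof}
After subtracting a small lift of its projection, we may assume that $c$ lies
in the kernel $\mathcal K$ of $C_*(B_\kappa)\ra C_*(B)$. We show that the complex
of moderate chains in $\mathcal K$, modulo the small ones, is acyclic in degree
$n$. Filter by the skeleta of $B$. The filtration has bounded length, and its
$p$th quotient is a sum of a small number of copies of
\[
  \Phi(A):=\ker\Bigl(C_*\bigl(\Delta^p\times K(A,m),\,\partial\Delta^p\times K(A,m)\bigr)
     \ra C_*(\Delta^p,\partial\Delta^p)\Bigr).
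\]
So it suffices to treat such a sum.

Regard $\Phi$ as a complex of functors of a finitely generated abelian group
$A$. In each degree it is a summand of a finite sum of functors
$A\mapsto\bZ[A^N]$, and these are projective by Yoneda's lemma. We have
$H_j\Phi(A)=\widetilde H_{j-p}(K(A,m))$, so $f_0(s)$ vanishes on homology in
degrees up to $d$. On a non-negative complex of projectives, a composite of
$d+1$ such maps is null-homotopic in degrees up to $d$ (see \cite{Ke}). Thus
\[
  f(s)=\partial h+h\partial
\]
in these degrees, with $h$ natural in $A$. By Yoneda's lemma again, $h$ is a
fixed finite combination of fixed linear substitutions in the labels. It
therefore preserves small chains and moderate chains. The same is true of $s^l$
when $l$ is small.

Now let $c$ be moderate with $\partial c$ small. Applying
Lemma~\ref{lem:digits} to each coefficient, write $c=R+fQ$, where $R$ and $Q$
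are polynomials in $z$ whose coefficients are chains, $R$ is small and $Q$ is
moderate. Then $f\,\partial Q=\partial c-\partial R$ is small, and hence so is
$\partial Q$. Substituting $s$ for $z$ gives
\[
  c-\partial h\bigl(Q(s)\bigr)=R(s)+h\bigl((\partial Q)(s)\bigr),
\]
and the right-hand side is small.
\end{proof}

\section{Factorising the Gauss map}\label{sec:gauss}

Fix a compact triangulated manifold $Y$ and a spin bundle $\gamma$ on it, with a
connection, whose classifying map $Y\ra\BSpin$ is $d$-connected. Since $L$ has
bounded geometry, we can construct, simplex by simplex, a small simplicial map
$\tau\colon L\ra Y$ and a small stable isomorphism $TL\cong\tau^*\gamma$. Both
extend over $D$, with no control on the size of the extension
$\bar\tau\colon D\ra Y$. We write $\gamma$ also for its pull-backs.

\begin{prop}\label{prop:factor}
There is a small $(k+2)$-connected complex $H$ and a factorisation of $\tau$,
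up to small homotopy, into small maps $L\ra H\ra Y$ such that:
\begin{enumerate}
\item the fundamental cycle of $L$ bounds a small chain in $H$;
\item the map $L\ra H$ extends to a lift of $\bar\tau$, up to homotopy
  relative to $L$;
\item every small loop in $H$ bounds a small disc.
\end{enumerate}
\end{prop}
\begin{proof}
For $3\le i\le k+2$ we construct a small complex $H_i$ and a simplicial
factorisation $L\ra H_i\ra Y$ with the following properties. The map to $\BSpin$
lifts to a $d$-connected map into the $i$-connected cover. Statement (2) holds.
Finally, $[L]$ bounds a small chain $c_i$ which is homologous, relative to $L$,
to the lifted disc.

Take $H_3=Y$. As $Y$ is fixed, $\tau[L]$ bounds some small chain $c$. The
integral of $p_I(\gamma)$ over $\bar\tau(D)$ differs from $P_I(g)$ by the
integral over $L$ of the transgression form between two small connections. So
all the Pontryagin numbers of the cycle $\bar\tau[D]-c$ are small. They detect
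$H_n(Y;\bQ)$, so this cycle is homologous to a small one. Adding that to $c$
gives $c_3$. This is the only place where $P(g)$ is used.

Suppose that $H_i$ has been constructed. The group $A=\pi_{i+1}(H_i)$ is $0$,
$\bZ/2$ or $\bZ$, and in the first case there is nothing to do. Otherwise let
$\kappa$ be a moderate cocycle representing the fundamental class in
$H^{i+1}(H_i;A)$, and put $X=(H_i)_\kappa$. This has a $d$-connected map to the
$(i+1)$-connected cover of $\BSpin$.

A lift of $L$ to $X$ is an $i$-cochain $q$ on $L$ with $\delta q=\kappa|_L$. One
exists because $\kappa|_L$ extends over $D$, and by Lemma~\ref{lem:smith} it can
be chosen moderate. The obstruction to extending the lift over $D$ lies in
$H^{i+1}(D,L;A)$. This group is zero unless $i=k$. If $i=k$ the obstruction is
$\kappa(c_i)-q[L]$, and we remove it by a moderate change to $q$ on one simplex.

Let $H'$ be a hull of the image of $L$ in $X$, and write $\pi$ for the projection
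to $H_i$. The disc lifts to $H'$, so the equations
\[
  \partial c'=[L],\qquad \pi c'-\partial w=c_i
\]
for chains $c'$ in $H'$ and $w$ in $H_i$ are soluble. Take a moderate solution.
The maps between successive connected covers of $\BSpin$ are injective on
rational homology, so $c'$ differs from the disc by a torsion class. After adding
a moderate cycle to $c'$ and solving again for $w$, we may assume that this class
is zero.

Now push $c'$ into $X$ and subtract the boundary of a lift of $w$. The result has
boundary $[L]$ and projection $c_i$. By Proposition~\ref{prop:compress} it is
homologous to a small chain $c_{i+1}$. Let $H_{i+1}$ be a hull of the subcomplex
generated by $c_{i+1}$ and the image of $L$. This completes the induction.

We may treat $H_{k+2}$ as a simplicial complex, by keeping its degenerate
simplices up to dimension $d$ as cells and subdividing twice. It remains to
arrange (3). Attach the cone on the one-skeleton. This gives (3), but makes $H_2$
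into a free abelian group. That group is generated by small spheres, each
consisting of a triangle and the cone on its boundary. In terms of these it has a
moderate basis $x_j=\sum_{a=0}^b2^a\xi_{j,a}$, with the $\xi_{j,a}$ small. Wedge
on two-spheres $u_{j,1},\dots,u_{j,b}$ and put $u_{j,0}=u_{j,b+1}=0$. The small
classes
\[
  \xi_{j,a}+2u_{j,a+1}-u_{j,a},\qquad 0\le a\le b,
\]
form a basis of the new $H_2$. Indeed, their sum with weights $2^a$ is $x_j$,
modulo the old $H_2$ they generate the $u_{j,a}$, and their number equals the
rank. Attach three-cells along small maps representing them, and call the result
$H$. It is $(k+2)$-connected. Since $Y$ is two-connected, the map to $Y$ has a
small extension over $H$.
\end{proof}

\section{Surgery below the middle dimension}\label{sec:below}

We now pass from chains to manifolds. The following is Wall's thickening
construction \cite[Chapter~1]{Wa1}, with attention paid to size.

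\begin{lem}\label{lem:thicken}
Let $M$ be a small $m$-manifold with a small map to $H$ and a small stable
isomorphism $TM\cong\gamma$. Let $Z$ be the mapping cylinder, and let $Z_j$ be the
union of $M$ and the cells of dimension at most $j$. If $j\le m/2$, there is a
small manifold $U_j$, obtained from $M\times[0,1]$ by attaching handles of index
at most $j$ to the interior of $M\times1$, which is homotopy equivalent to $Z_j$
relative to $M$ by small maps and homotopies. The isomorphism extends to a small
stable isomorphism $TU_j\cong\gamma$.
\end{lem}
\begin{proof}
Suppose that $U_{j-1}$ has been built. The attaching maps of the $j$-cells give
small spheres in $U_{j-1}$. By general position we push them off the cores of the
handles and into the upper boundary, and make them disjoint small embeddings. The
cells give small stable trivialisations of their normal bundles. These bundles
have rank greater than $j-1$, so the trivialisations come from small framings.
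Attach handles with these framings.
\end{proof}

\begin{prop}\label{prop:filling}
The sphere $L$ bounds a small manifold $W$ which has a small map to $H$ and a
small stable isomorphism $TW\cong\gamma$, both extending those on $L$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:thicken} to $M=L\times D^q$, where $q>k+2$ is bounded but
large enough for all the cells to be attached. We get a small manifold
$N\simeq H$ of dimension $n+q$, with $L\times D^q\subset\partial N$. Triangulate
$N$ in general position with respect to $L$ and to a small chain $c$ which $L$
bounds. The intersection numbers of the $q$-simplices with $c$ form a small
cocycle $u$.

Let $\phi_0\colon\partial N\ra S^q$ be the Pontryagin--Thom map of a thin tube
around $L$. It sends the $(q-1)$-skeleton to the base point, and its degrees on the
$q$-simplices are given by $u$. By Proposition~\ref{prop:factor}(2), the framed
sphere $L$ bounds a framed disc in $N$, of uncontrolled size. So $\phi_0$ has a
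continuous extension $\phi\colon N\ra S^q$. Since
$H^q(N,\partial N)\cong H_n(N)=0$, we can deform $\phi$ relative to $\partial N$ so
that it sends the $(q-1)$-skeleton to the base point and has degrees $u$.

We make $\phi$ small one skeleton at a time, as in \cite{CDMW}. On the
$q$-simplices use small maps of the same degrees. Suppose that $\phi$ is small on
the boundary of a $j$-simplex, where $j>q$. By Lemma~\ref{lem:standard}(3) there
is a small extension over the simplex. The group $\pi_j(S^q)$ is finite, so we can
add one of finitely many fixed maps to make this extension homotopic to $\phi$
relative to the boundary.

Finally, smooth $\phi$ and put it in general position with respect to the point
$\phi_0(L)$. The preimage $W$ of this point is small and has a small normal
framing.
\end{proof}

Put $r=\lfloor n/2\rfloor$, so that $r\ge2$. The bundle $\gamma$ is trivial on the
$(k+2)$-skeleton of $H$. This gives $W$ a stable parallelisation, whose restriction
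to $L$ extends over $D$.

\begin{prop}\label{prop:connected}
The manifold $W$ can be chosen to be $(r-1)$-connected, with $H_r(W)$ generated by
a small number of small spheres which bound small discs in $H$. If $r\ge3$ we can
also arrange that small loops in $W$ bound small discs.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:thicken} to $W$ with $j=r$, and replace $W$ by the upper
boundary of $U_r$. Seen from this end, the handles have index at least $n+1-r$.
Also, $U_r\ra Z$ is $r$-connected and $Z$ is $(k+2)$-connected. So the new $W$ is
$(r-1)$-connected.

The group $H_r(U_r)$ is generated by the attaching spheres of the $(r+1)$-cells of
$Z$. We push these off the cores of the handles and into $W$. They generate
$H_r(W)$ when $n$ is odd, and they do so together with the belt spheres of the
$r$-handles when $n$ is even. For the last statement, contract the loop in $Z_r$
using Proposition~\ref{prop:factor}(3), and push the disc into $W$ in the same way.
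\end{proof}

\section{Surgery in the middle dimension}\label{sec:middle}

Let $e_1,\dots,e_t$ be the generators of $H_r(W)$ just found. The classes on which
one would normally do surgery are only moderate combinations of them. In each
parity we stabilise so that small classes will do.

\subsection{The even case}
Suppose that $n=2r$, so that $r\ge3$, and put $\ep=(-1)^r$. There is a small matrix
$\psi$ such that $\psi+\ep\psi^T$ is the intersection matrix of the $e_i$ and
$\psi(x,x)$, taken mod $2$ if $r$ is odd, is the quadratic refinement $\mu(x)$ given
by the stable parallelisation. A \emph{Lagrangian} is a summand of half rank on
which the intersection form and $\mu$ vanish.

The closed manifold $W\cup D$ is stably parallelised, so its signature is zero. If
its Kervaire invariant is not zero, then this dimension contains an
$(r-1)$-connected closed framed manifold of Kervaire invariant one, and we take the
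connected sum of $W$ with a fixed such manifold. So we may assume that $H_r(W)$ has
a Lagrangian.

\begin{lem}\label{lem:lagrangian}
After connected sum with a small number of copies of $S^r\times S^r$, there is a
Lagrangian with a basis consisting of small combinations of the $e_i$ and the new
spheres.
\end{lem}
\begin{proof}
First we find a Lagrangian with a moderate basis $x_1,\dots,x_h$. By
Lemma~\ref{lem:smith}, $H_r(W)$ has a moderate basis, and saturating a moderate
sublattice gives a moderate sublattice.

If $r$ is even we use Vaaler's theorem \cite{Va}. It implies that a non-singular
rational quadratic form in $2h$ variables, with integer coefficients at most $M$ and
with a totally isotropic subspace of dimension $h$, has such a subspace of height
$\exp O(h^2+h\log M)$. We saturate this subspace. If $r$ is odd, symplectic
Gram--Schmidt gives a rational isotropic subspace of half rank whose coordinates are
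ratios of Pfaffians. Saturate it, and complete it to a moderate symplectic basis by
solving linear equations. An even number of the resulting planes have Arf invariant
one. Pair these off; a bounded change of basis in each pair and in each remaining
plane then gives a Lagrangian.

The matrix $\psi(x_i,x_j)$ has the form $\theta-\ep\theta^T$ with $\theta$ moderate.
Choose small polynomials $\xi_i(z)$, with vector coefficients, and $\theta_{ij}(z)$,
whose values at $2$ are $x_i$ and $\theta_{ij}$. The small polynomial
\[
  G_{ij}(z,w):=\psi\bigl(\xi_i(z),\xi_j(w)\bigr)-\theta_{ij}(z)+\ep\,\theta_{ji}(w)
\]
vanishes at $(2,2)$. Dividing $G_{ij}(z,w)-G_{ij}(z,z)$ by $w-z$ gives a small
quotient. So does dividing $G_{ij}(z,z)$ by $z-2$, as in Lemma~\ref{lem:digits}.
Therefore
\[
  G_{ij}=(z-2)G'_{ij}+(w-2)G''_{ij}
\]
with $G'_{ij}$ and $G''_{ij}$ small. Let $b$ be a small number exceeding all the
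degrees which occur.

Let $\Lambda$ be free on generators $v_{i,a}$, for $1\le i\le h$ and $0\le a\le b$.
Identify $\Lambda^*$ with the $h$-tuples of polynomials of degree at most $b$, so
that $G$ becomes a bilinear form on $\Lambda$. Let $\iota\colon\Lambda\ra H_r(W)$
send $v_{i,a}$ to the coefficient of $z^a$ in $\xi_i$. Let
$\alpha\colon\Lambda\ra\bZ^{hb}$ have as its components the functionals $(z-2)z^a$,
for $a<b$, in each of the $h$ places. The displayed formula says that
\[
  G(v,v')=\alpha v\cdot\beta'v'+\beta''v\cdot\alpha v'
\]
for some small matrices $\beta'$ and $\beta''$. Put $\beta=-\beta'-\ep\beta''$.
Modulo forms of the type $\chi-\ep\chi^T$, the pull-back of $\psi$ by $\iota$ is then
$-\alpha v\cdot\beta v'$. So the intersection form and $\mu$ vanish on the image of
the small map
\[
  (\iota,\alpha,\beta)\colon\Lambda\ra H_r(W)\oplus\bZ^{hb}\oplus\bZ^{hb}
    =H_r\bigl(W\,\#\,hb(S^r\times S^r)\bigr).
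\]
The map $\alpha$ is onto, and its kernel has basis $\sum_a2^av_{i,a}$. These vectors
are sent by $\iota$ to the $x_i$. Hence $(\iota,\alpha,\beta)$ is split injective. Its
image has rank $h+hb$, and so is a Lagrangian.
\end{proof}

\begin{prop}\label{prop:even}
If $n$ is even then $L$ bounds a small contractible manifold.
\end{prop}
\begin{proof}
Represent the basis from Lemma~\ref{lem:lagrangian} by small immersed spheres in
general position. Add a small number of kinks, so that all the double points cancel in
pairs. The Whitney circles can be chosen small, and they bound small discs by
Proposition~\ref{prop:connected}. As $r\ge3$, general position makes these discs
embedded, disjoint, and disjoint from the spheres in their interiors. Perform all the
Whitney moves at once.

The spheres are now disjointly embedded. Their normal bundles are trivial because $\mu$
vanishes, so they have small framings by Lemma~\ref{lem:standard}(3). Surgery on them
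gives a small manifold, which is contractible by \cite[Lemma~7.1]{KM}.
\end{proof}

\subsection{The odd case}
Suppose that $n=2r+1$ and put $\eta=(-1)^{r+1}$. We use the standard properties of
linking numbers under surgery, for which see \cite{KM,Wa2}.

\begin{prop}\label{prop:odd}
If $n$ is odd then $L$ bounds a small contractible manifold.
\end{prop}
\begin{proof}
Make the $e_i$ into disjoint small embeddings. The discs in $H$ give them small
framings compatible with the stable parallelisation. Do surgery on a subset which is a
basis of $H_r(W;\bQ)$. By duality the meridians of these spheres are rationally
null-homologous in their exterior, so the new $H_r$ is finite. It is generated by the
meridians and the remaining spheres.

We may thus assume that $A=H_r(W)$ is finite. Its order is moderate. Let $\Psi$ be the
rational linking matrix of the framed spheres $e_i$. It satisfies $\Psi^T=\eta\Psi$,
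and its numerators and denominators are moderate. Surgery on any framed link of
$r$-spheres with linking matrix $\Theta$ preserves $(r-1)$-connectivity and, if
$\det\Theta\ne0$, multiplies the order of $H_r$ by $|\det\Theta|$. So it suffices to
find a small framed link with $|\det\Theta|=1/|A|$.

We claim first that there are moderate integer matrices $Q$, $X$ and $Z$ with
\begin{equation}\label{eq:Q}
  |\det Q|=|A|,\qquad Q^{-1}=X^T\Psi X+Z+\eta Z^T .
\end{equation}
If $r$ is even, the linking form on $A$ is non-singular and alternating. It is
therefore presented by a sum $Q$ of blocks
$\left(\begin{smallmatrix}0&a\\-a&0\end{smallmatrix}\right)$. If $r$ is odd,
$x\mapsto\frac12x^T\Psi x$ descends to the quadratic refinement $A\ra\bQ/\bZ$ of the
linking form defined by the stable parallelisation. By \cite[Corollary~1.10.2]{Ni}, a
non-singular quadratic form on a finite group is the discriminant form of a positive
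definite even lattice, of any rank which exceeds the number of generators and lies in
the right class mod $8$. We take the rank to be at most $\log_2|A|+8$. In a reduced
basis \cite{LLL} the product of the diagonal entries of the Gram matrix $Q$ is at most
$2^{(\text{rank})^2}|A|$, so $Q$ is moderate.

In either case let the columns of $X$ express the generators of
$\operatorname{coker}Q\cong A$ in terms of the $e_i$, with coefficients at most $|A|$.
Then $Q^{-1}-X^T\Psi X$ is integral and $\eta$-symmetric with even diagonal. This proves
the claim.

Next we remove the large entries. Let $y=(y_i)$ be a vector in the domain of $X$, and
introduce variables $u=(u_{i,a})$, where $a$ runs over the binary digits of the entries
of $X$ and $Z$. Write the equations $u_{i,0}=y_i$ and $u_{i,a+1}=2u_{i,a}$ as $Ju=Ry$.
Here $J$ and $R$ are small and $J$ is unimodular. The digits form small matrices $X_1$
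and $Z_1$ with $X=X_1J^{-1}R$ and $Z=Z_1J^{-1}R$. On triples $(y,u,v)$, with $v$ of the
same size as $u$, define
\[
  B\bigl((y,u,v),(y',u',v')\bigr):=y^TZ_1u'+v^T(Ju'-Ry'),
\]
and let $\Theta$ be the sum of $B+\eta B^T$ and the form $(X_1u)^T\Psi(X_1u')$.

Make the unimodular substitution $u=J^{-1}Ry+w$. Then $v$ pairs only with $w$, by way of
$J$. So $\det\Theta$ is, up to sign, the determinant of the $(y,y')$ block. By
\eqref{eq:Q} that block is $Q^{-1}$, and hence $|\det\Theta|=1/|A|$.

Finally, $\Theta$ is the linking matrix of a small framed link. Take an unknot for each
coordinate of $y$ and $v$. For each coordinate of $u$, tube together parallel copies of
the $e_i$ as prescribed by $X_1$. Add the off-diagonal entries of $B+\eta B^T$ by tubing
components to meridians of other components. Its diagonal entries are zero. All of this
takes a small number of copies and tubes.
\end{proof}

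\subsection{The Main Theorem}

\begin{thm}\label{thm:main}
For each $k\ge4$ there is a constant $C$ such that every metric $g$ of bounded geometry
and volume $V$ on $S^k$ satisfies
\[
  C^{-1}\bigl(V+P(g)\bigr)\le \Fill(g)\le C\bigl(V+P(g)\bigr)^C .
\]
\end{thm}
\begin{proof}
A disc filling contains a collar of volume $V$ and has bounded Pontryagin forms. This
gives the lower bound.

For the upper bound, $L$ bounds a small contractible manifold by
Propositions~\ref{prop:even} and~\ref{prop:odd}. Its boundary is the standard sphere and
$n\ge5$, so it is diffeomorphic to a disc \cite[Section~9]{Mi}. Interpolating across a
collar, we may assume that its boundary metric is exactly $g$. Scaling by a small factor
$\lambda$ gives it bounded geometry. Join $\lambda^2g$ to $g$ by a slowly warped collar of
length $O(1+\log\lambda)$. The result is a disc filling of small volume, and by
Section~\ref{sec:defs} this is enough.
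\end{proof}

\section{The growth of the filling function}\label{sec:growth}

In the next two propositions $k=4j-1$ with $j\ge2$.

\begin{prop}\label{prop:upper}
There is a constant $C$ such that $P(g)\le e^{CV}$.
\end{prop}
\begin{proof}
Suppose first that $p_I=p_ip_{I'}$ is decomposable. Then
$P_I(g)=\int_L\omega\wedge p_{I'}$ for any primitive $\omega$ of $p_i$ on $L$. Take a
triangulation of bounded degree with $O(V)$ simplices. The minors of its coboundary
matrices are at most $e^{O(V)}$, by Hadamard's inequality. Cramer's rule and the de Rham
theorem then give a primitive of size $e^{O(V)}$.

For the remaining monomial $p_j$, the integral of the Hirzebruch $L$-form over $D$ is, up to
sign, the eta invariant of $g$ \cite{APS}. This is $O(V)$ by \cite{CG}, and the coefficient
of $p_j$ in the $L$-form is not zero.
\end{proof}

The following examples are in the spirit of Milnor's triangulated three-spheres with
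exponentially large Hopf invariants (see \cite{Gr2}). The idea of obstructing discs by
linking two Pontryagin classes comes from \cite{MW}.

\begin{prop}\label{prop:lower}
There are metrics $g_\ell$ of bounded geometry and volume $O(\ell)$ on $S^k$, and a constant
$c>0$, such that $P(g_\ell)\ge c\,2^\ell$ for all large $\ell$.
\end{prop}
\begin{proof}
Write $S^k=U'\cup U$, with $U'=D^4\times S^{k-4}$ and $U=S^3\times D^{k-3}$, and give it a
stable framing. Choose an embedding $e$ of $U$ in its own interior which has degree two on
$H_3$. Since $\pi_3\SO(k-3)\ra\pi_3\SO$ is onto, we may twist $e$ and deform the framing so
that $e$ preserves it. Let $E$ be the closure of $U\setminus e(U)$. Then
\[
  S^k=U'\cup E\cup\dots\cup E\cup U,
\]
with $\ell$ copies of $E$, all framed alike. The cores of the two end pieces have linking
number $\pm2^\ell$.

Now we alter the end pieces. As $L_k(\bZ)=0$, every normal invariant of $U$ or $U'$ relative
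to the boundary is realised by a homotopy equivalence which is a diffeomorphism near the
boundary \cite[Chapter~10]{Wa1}. Using elements of infinite order in $\pi_4(G/O)$ and
$\pi_{4j-4}(G/O)$, we obtain fixed manifolds $\widetilde U'\simeq U'$ and
$\widetilde U\simeq U$. Relative to the framing on the boundary, $p_1$ is rationally non-zero
on the first and $p_{j-1}$ is rationally non-zero on the second. Substituting them for $U'$ and
$U$ gives a homotopy sphere. We make it standard by connected sum with one of finitely many
homotopy spheres, over which the framing extends. Fixed metrics on the pieces give a metric
$g_\ell$ of bounded geometry and volume $O(\ell)$.

Choose a connection on the stable tangent bundle which is fixed on the two end pieces and is
the trivial connection of the framing elsewhere. It differs from the Levi-Civita connection by
a bounded amount. Let $\alpha$ and $\beta$ be its Pontryagin forms $p_1$ and $p_{j-1}$, and let
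$d\omega=\alpha$. Then
\[
  P_{(1,j-1)}(g_\ell)=\int\omega\wedge\beta+O(\ell).
\]
Both forms are supported in the end pieces, so the integral is a sum of four linking terms. The
term pairing $\alpha$ on $\widetilde U'$ with $\beta$ on $\widetilde U$ is a non-zero constant
times $2^\ell$.

If $j>2$ then $H^4(U,\partial U)=0$ and $H^3(U')=0$. So the other mixed term vanishes, and the
two terms within a single piece do not depend on $\ell$. If $j=2$ then $\alpha=\beta$ and the
two mixed terms are equal. The term within $\widetilde U'$ is again constant. The term within
$\widetilde U$ is an affine function of the self-linking number $s_\ell$ of its framed core, and
$s_{\ell+1}=4s_\ell+s_1$. In every case the integral is $a2^\ell+a'4^\ell+O(1)$ with $a\ne0$, and
the proposition follows.
\end{proof}

Combining these two propositions with Theorem~\ref{thm:main} gives the following.

\begin{thm}\label{thm:growth}
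Let $k\ge4$. If $k\not\equiv3$ mod $4$ then $F_k$ is bounded by a polynomial. If $k\equiv3$ mod
$4$ then there are constants $c,C>0$ with $e^{cV}\le F_k(V)\le e^{CV}$ for all large $V$.
\end{thm}

\appendix
\section{Appendix: Constructions which preserve smallness}

Each construction below may raise the size of its input to a fixed power. In the main text they
are applied in a bounded number of rounds, although a single round may involve a small number of
spheres or discs.

\begin{lem}\label{lem:standard}
\leavevmode
\begin{enumerate}
\item A small manifold has a small triangulation. A map with small Lipschitz constant can be
smoothed, or approximated simplicially on a small subdivision, by a small homotopy.
\item Small maps between small manifolds can be put in general position by small homotopies.
Images which are generically disjoint are then separated, and transverse intersections have their
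angles bounded below, by the reciprocal of a small number. In particular, generic embeddings and
transverse preimages are small.
\item A small null-homotopic map from a sphere to a fixed simply connected finite complex has a
small null-homotopy. Consequently a small trivial bundle of rank at least three over a sphere has a
small framing, and if the rank exceeds the dimension of the sphere then this framing can be chosen
to induce a given small stable framing, up to small homotopy.
\item Handle attachment and surgery along small framed embeddings preserve smallness. So do Whitney
moves along small embedded discs for $r$-spheres in a $2r$-manifold, $r\ge3$.
\end{enumerate}
\end{lem}
\begin{proof}
After scaling by a small factor the manifolds have bounded geometry and the maps have bounded
derivatives. Statement (1) is then the usual one in bounded geometry.

For (2), perturb the maps at random in a small number of charts, using bump functions. The failure
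of general position is the condition that a one-jet at a point, or a pair of one-jets at two points,
lies in a fixed semi-algebraic set. The codimension of this set exceeds the dimension $m$ of the
space of points or pairs. Choose a $\delta$-net in that space; it has $T^{O(1)}\delta^{-m}$ points.
At each of them the probability of coming within $T^{O(1)}\delta$ of the bad set is at most
$T^{O(1)}\delta^{m+1}$. So for some $\delta$ with small reciprocal there is a perturbation which stays
at distance $\delta$ from the bad set everywhere. Apply this first to single points. The bound on
second derivatives then deals with pairs of nearby points, and a second, finer perturbation deals
with the remaining pairs.

The first statement of (3) is Manin's theorem \cite{Ma} that a null-homotopic $\lambda$-Lipschitz map
into a simply connected finite complex has a null-homotopy whose Lipschitz constant is polynomial in
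$\lambda$. For the others, trivialise over the two hemispheres by radial parallel transport, and apply
the theorem to maps into a spin group or a Stiefel manifold.

For (4), insert the standard pieces by means of the given tubular neighbourhoods, and interpolate the
metrics across collars. The identifications and their inverses are small, so the resulting metric is
small. A Whitney move also needs a frame field along the disc which extends a given small one on the
boundary. This is a null-homotopy in the simply connected Stiefel manifold $V_{r-1}(\bR^{2r-2})$, so
(3) provides a small one. The exponential map then gives a small embedding of the standard model
\cite[Section~6]{Mi}.
\end{proof}

\end{document}
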